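\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tp}{\bar\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Global stability of the normal shock in a duct]{Global stability of the normal shock in a duct\\ for the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

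\begin{abstract}
We prove that a plane transonic shock of arbitrary strength, standing in a straight duct with periodic cross-section and prescribed exit pressure, is asymptotically stable up to translation for the full three-dimensional Euler equations of a polytropic gas. The perturbations are small and smooth. They need no symmetry and may carry vorticity and entropy. The solution exists for all time, has a single smooth shock front, and converges faster than any power of time. We also prove global stability of every uniform subsonic flow fed by a reservoir.

The proof combines a second order energy for the pressure, which the shock dissipates, with a Fourier estimate for the linearized problem. The latter loses derivatives, because some acoustic rays never leave the duct.
\end{abstract}

\keywords{Compressible Euler equations, transonic shock, global existence, asymptotic stability}
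\subjclass[2020]{35L67, 35Q31, 35B35, 76H05}

\maketitle

\section{Introduction}

We study the long time behavior of a gas which enters a duct at supersonic speed, passes through a shock, and leaves at a given pressure. This is the time-dependent form, for a straight duct, of the transonic shock problem of Courant and Friedrichs \cite{CF}. The gas has no viscosity, heat conduction or friction.

Let $\TT$ be a flat torus, let $L>0$ and $\gamma>1$, and write $(x,y)\in(-L,L)\times\TT$. The state $\cU=(\rho,\bu,p)$ consists of the density, the velocity and the pressure. With $e=\frac12\rho|\bu|^2+\frac{p}{\gamma-1}$, the problem is
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\dv(\rho\bu)=0,\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p=0,\\
e_t+\dv((e+p)\bu)=0,\\
\cU=\cU_-\ \text{ at }x=-L,\qquad p=p_+\ \text{ at }x=L.
\end{cases}
\end{equation}
Here $\cU_\pm=(\rho_\pm,U_\pm e_1,p_\pm)$ are the constant states of a standing normal shock. They satisfy the Rankine--Hugoniot conditions, and $U_->c_-$, $0<U_+<c_+$, where $c=(\gamma p/\rho)^{1/2}$ is the speed of sound. Placing the jump at any plane $x=x_0$ inside the duct gives a steady solution.

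By a \emph{shock solution} we mean a smooth front $x=\phi(t,y)$ together with a solution of \eqref{euler} which is smooth up to the boundary on each side
\[
\Omega_\pm(t)=\{\pm(x-\phi(t,y))>0\}
\]
and satisfies the Rankine--Hugoniot and entropy conditions. Smooth data $(\phi_0,\cU_0)$ are \emph{compatible} if the Taylor series in $t$ determined by the equations satisfies the jump and boundary conditions to all orders. For instance, every smooth perturbation of the steady shock supported away from the front and the two ends is compatible. We assume
\begin{equation}\label{data}
\|\phi_0\|_{H^{68}(\TT)}+\sum_\pm\|\cU_0-\cU_\pm\|_{H^{68}(\Omega_\pm(0))}\le\delta .
\end{equation}
For such data, with $\delta$ small, a shock solution exists locally in time by the work of Majda \cite{Majda}. We measure its distance from the steady shock at $x_0$ by
\[
d_j(t;x_0)=\|\phi(t)-x_0\|_{C^j(\TT)}+\sum_\pm\|\cU(t)-\cU_\pm\|_{C^j(\Omega_\pm(t))}.
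\]
The main result is the following.

\begin{theorem}\label{main}
For every $\gamma>1$, every duct and every normal shock $\cU_\pm$ there are $\delta_0,C>0$ with the following property. Smooth compatible data satisfying \eqref{data} with $\delta\le\delta_0$ generate a unique shock solution of \eqref{euler}, defined for all $t\ge0$. There is a constant $\phi_\infty$ such that
\[
|\phi_\infty|+(1+t)^2d_2(t;\phi_\infty)\le C\delta,\qquad t\ge0 .
\]
Moreover, $d_j(t;\phi_\infty)=O(t^{-n})$ as $t\to\infty$ for all $j,n\in\mathbb N$.
\end{theorem}

The method also applies to a subsonic flow without a shock, which comes from a reservoir.

\begin{theorem}\label{sub}
Let $\cU_+$ be any constant state with $0<U_+<c_+$. Consider the Euler equations in $(0,L)\times\TT$ with $p=p_+$ at $x=L$. At $x=0$, require that the transversal velocity vanish and that $p\rho^{-\gamma}$ and $\frac12|\bu|^2+\frac{c^2}{\gamma-1}$ take the same values as for $\cU_+$. Then smooth compatible data sufficiently close to $\cU_+$ in $H^{68}$ generate a unique global smooth solution. It converges to $\cU_+$ in every $C^j$ faster than any power of $t$.
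\end{theorem}

Both theorems contain the two-dimensional case. They also cover rectangular ducts with slip walls, for data whose reflections across the walls are smooth. We do not treat curved walls, and we have not tried to lower the index $68$.

Two mechanisms produce the decay. The stream carries vorticity and entropy out of the duct, and the shock absorbs a part of every sound wave that hits it. However, sound waves with zero axial group velocity reach the shock only by diffraction. At transversal frequency $k$ there are modes whose decay rate is of order $|k|^{-2}$, so the linearized problem has no spectral gap.

The proof is organized as follows. In Section \ref{preliminaries} we recall the local theory and fix the front. In Section \ref{pressure} we derive a boundary value problem for the pressure. Section \ref{Fourier} treats its linear part by the Fourier transform and gives an estimate with a loss of derivatives. Section \ref{estimates} contains energy estimates for the nonlinear problem, which lose none. The two are combined in Section \ref{decay}, and the theorems are proved in Section \ref{conclusions}.

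We close with the relation to earlier work. Steady transonic shocks in several dimensions have a large literature, see for instance \cite{ChF,XY}. Their stability for all time was studied by Liu \cite{Liu} and by Rauch, Xie and Xin \cite{RXX} for the quasi-one-dimensional nozzle model, and by Xin and Yin \cite{XY} for symmetric flows. In these works the evolution has one space variable. For multidimensional perturbations, the theory of Majda \cite{Majda}, Blokhin (see \cite{BT}) and M\'etivier \cite{Met} is local in time. So are the persistence theorems for shocks in ducts of Yuan \cite{Yuan} and of Fang, Xiang and Xiao \cite{FXX}. Ginsberg and Rodnianski \cite{GR} obtained global results without symmetry for weak expanding shocks in the irrotational model. To our knowledge, global stability of a shock for the full Euler system under general multidimensional perturbations has remained open. Theorem \ref{sub} is a three-dimensional counterpart of the one-dimensional results on boundary damping in \cite{GL,CBA}.

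Several of our tools are known. The reduction of the linearized shock problem to a wave equation for the pressure, with energy integrals for its second derivatives, is due to Blokhin \cite{BT}. The resulting boundary condition has the form of a second order absorbing condition \cite{EM}, and our energy for it is of the type used by Ha-Duong and Joly \cite{HJ}. Exponential weights in the direction of transport are standard in boundary stabilization \cite{CBA}. Polynomial decay in the presence of a flat family of trapped rays is familiar for damped waves \cite{BH}. The pairing of a bounded high norm with a decaying low norm follows Guo and Tice \cite{GT}. The main point here is a nonlinear estimate of top order, for all the unknowns and the free front, whose constant does not grow with time.

\section{Preliminaries}\label{preliminaries}

We use the following standard form of the local theory.

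\begin{prop}\label{local}
There is $\eta_0>0$ such that smooth compatible data with $d_2(0;0)<\eta_0$ generate a unique shock solution on a maximal interval $[0,t^*)$. If $t^*<\infty$, then $\sup_{t<t^*}d_2(t;0)\ge\eta_0$. The same holds, without the front, for the problem in Theorem \ref{sub}.
\end{prop}

Shocks in a polytropic gas are uniformly stable. Hence existence near the front is given by \cite{Majda}, and the continuation criterion, which involves only Lipschitz norms, by \cite[Section 4]{Met}. The ends of the duct are noncharacteristic and carry maximal strictly dissipative conditions, for which we refer to \cite{RM} and \cite[Chapter 11]{BS}. The boundaries are disjoint, so these results combine by finite speed of propagation.

We choose units so that $\rho_+=c_+=1$, and we put
\[
M=U_+\in(0,1),\qquad \beta=\sqrt{1-M^2},\qquad \mu=c_-^2/U_-^2\in(0,1).
\]
Behind the shock we use the unknown $W=(P,u,S)$, where
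\[
P=\tfrac1\gamma\log(p/p_+),\qquad u=(u_1,v)=\bu-Me_1,\qquad S=P-\log\rho .
\]
Then $c^2=\exp((\gamma-1)P+S)$. With $D=\partial_t+\bu\cdot\nabla$, the equations read
\begin{equation}\label{prim}
DP+\dv u=0,\qquad c^{-2}Du+\nabla P=0,\qquad DS=0 .
\end{equation}

A perturbation ahead of the shock disappears in finite time. We postpone it to Section \ref{conclusions} and \emph{assume until then that $\cU=\cU_-$ in $\Omega_-(t)$}. The unit normal of the front and the normal speed of the incoming gas relative to it are
\[
\mathbf n=\frac{(1,-\nabla_y\phi)}{\sqrt{1+|\nabla_y\phi|^2}},\qquad m=\frac{U_--\phi_t}{\sqrt{1+|\nabla_y\phi|^2}} .
\]
The Rankine--Hugoniot conditions give the state just behind the front:
\begin{equation}\label{RH}
\begin{gathered}
p=p_-+\frac{2\rho_-}{\gamma+1}(m^2-c_-^2),\qquad
\rho=\frac{(\gamma+1)\rho_-m^2}{(\gamma-1)m^2+2c_-^2},\\
\bu=U_-e_1-\frac{2}{\gamma+1}\Big(m-\frac{c_-^2}{m}\Big)\mathbf n .
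\end{gathered}
\end{equation}
For the steady shock they yield
\begin{equation}\label{steady}
\rho_-U_-=M,\qquad M^2=\frac{\gamma-1+2\mu}{2\gamma-(\gamma-1)\mu},\qquad U_--M=\frac{2\beta^2}{(\gamma+1)M}.
\end{equation}

Next we fix the front. Let $\phi_*$ be a constant with $|\phi_*|\le L/2$, to be chosen later. Put $\psi=\phi-\phi_*$ and $\ell=L-\phi_*$. We pull $W$ back to $\Omega=(0,\ell)\times\TT$ by the map
\[
(x,y)\mapsto\big(\phi_*+x+(1-x/\ell)\psi(t,y),\,y\big),
\]
and keep its name. The front becomes $\Sigma=\{x=0\}$. A change of $\phi_*$ only dilates $x$ by a factor between $\frac13$ and $3$. Hence the norms of $W$ defined below are uniformly equivalent for all choices of $\phi_*$.

Write $d\psi=(\psi_t,\nabla_y\psi)$ and $Z=(W,\psi,d\psi)$, and let $\partial_0,\dots,\partial_3$ be the derivatives in $t,x,y_1,y_2$. The system \eqref{prim} becomes
\begin{equation}\label{sym}
\sum_{i=0}^3A_i(x,Z)\partial_iW=0,\qquad P=0\ \text{ at }x=\ell .
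\end{equation}
The matrices $A_i$ are smooth and symmetric. At $Z=0$ they are constant, $A_0$ is the identity, and
\begin{equation}\label{A1}
A_1W\cdot W=M|W|^2+2Pu_1 .
\end{equation}

We denote by $\partial^\alpha$ derivatives in all four variables, and by $\tp^\alpha$ the tangential ones, in $(t,y)$. At a fixed time we set
\[
\|f\|_j^2=\sum_{|\alpha|\le j}\|\partial^\alpha f\|_{L^2(\Omega)}^2,\qquad
|f|_j^2=\sum_{|\alpha|\le j}\|\partial^\alpha f\|_{L^2(\partial\Omega)}^2,
\]
and $\cH_j^2=\|W\|_j^2+|W|_j^2$. The trace theorem gives $\cH_j\le C\|W\|_{j+1}$.

The symbol $R_j$ stands for any finite sum of products of components
\[
\Phi(x,Z)\,\partial^{\alpha_1}Z\cdots\partial^{\alpha_l}Z,\qquad l\ge2,\quad |\alpha_i|\le j,\quad \sum_i|\alpha_i|\le j+1,
\]
where $\Phi$ is smooth and at least one of the $l$ factors is not $\psi$ itself. A derivative of $R_j$ is of the form $R_{j+1}$. In this notation \eqref{RH} and \eqref{steady} give, on $\Sigma$,
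\begin{equation}\label{jump}
\begin{aligned}
P&=-\frac{4M}{\gamma+1}\psi_t+R_0, &\qquad u_1&=\frac{2(1+\mu)}{\gamma+1}\psi_t+R_0,\\
v&=\frac{2\beta^2}{(\gamma+1)M}\nabla_y\psi+R_0, & S&=s_0\psi_t+R_0,
\end{aligned}
\end{equation}
with a constant $s_0$ whose value is not needed. The right-hand sides depend only on $d\psi$, and their linear part is injective. Therefore, near zero,
\begin{equation}\label{Gamma}
d\psi=\Gamma(W|_\Sigma),\qquad \Gamma\text{ smooth},\quad\Gamma(0)=0 .
\end{equation}

For $N\ge2$ we shall work under the hypothesis
\begin{equation}\label{H}
\sum_{|\alpha|\le\lfloor N/2\rfloor+1}\|\partial^\alpha Z(t)\|_{L^\infty}\le\eps(t)\le\eps_N .
\end{equation}
The numbers $\eps_N\in(0,1)$ are small and decrease with $N$. The constants $\eps_N$, $C$ and $c_0>0$ depend only on $N$, $\gamma$, the duct and the steady shock. In particular, they do not depend on time or on $\phi_*$.

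\begin{lem}\label{rem}
Assume \eqref{H}. Then $\|R_j\|_0+|R_j|_0\le C\eps\cH_j$ for $j\le N$. If $d\psi$ is differentiated at most $N-1$ times in $R_N$, then $\|R_N\|_0\le C\eps\|W\|_N$.
\end{lem}

\begin{proof}
By \eqref{Gamma}, \eqref{H} and the chain rule, $|d\psi|_j\le C|W|_j$ for $j\le N$. In each product we put in $L^2$ a factor of highest order which is not $\psi$ itself. The other factors have order at most $(N+1)/2$, so they are bounded by $\eps$. For the last claim we also use $|W|_{N-1}\le C\|W\|_N$.
\end{proof}

\section{Equation for the pressure}\label{pressure}

We introduce the constant vector fields
\[
T=\partial_t,\qquad X=\beta^2\partial_x-M\partial_t,\qquad Y=\beta\nabla_y ,
\]
and write $Y^2=\beta^2\Delta_y$. With $D_0=\partial_t+M\partial_x$ we have
\[
\Box:=T^2-X^2-Y^2=\beta^2(D_0^2-\Delta).
\]
We also need the boundary operators
\[
\cB_1=X-aT,\quad a=\frac{1+\mu}{2M},\qquad\qquad \cB_2=2MTX-(1+\mu)T^2+Y^2 .
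\]

\begin{lem}\label{wave}
There is a smooth symmetric matrix $h^{ij}(x,Z)$, vanishing at $Z=0$, such that
\begin{equation}\label{box}
\Box P+h^{ij}\partial_i\partial_jP=R_1,\qquad\text{and hence}\qquad\Box P=R_2 .
\end{equation}
In these remainders $d\psi$ is differentiated at most once. On $\Sigma$ we have
\begin{gather}
Tv=-\frac{\beta^2}{2M^2}\nabla_yP+R_1,\qquad \operatorname{curl}_yv=R_1,\qquad M\dv_yv=\cB_1P+R_1,\label{bv}\\
\cB_2P=R_2,\qquad\qquad 2M\,TXP=\mu T^2P+X^2P+R_2 .\label{bP}
\end{gather}
\end{lem}

\begin{proof}
In the original coordinates, \eqref{prim} implies
\[
D^2P-\dv(c^2\nabla P)=\sum_{i,j=1}^3\partial_iu_j\,\partial_ju_i .
\]
Changing variables and multiplying by $\beta^2$ gives \eqref{box}.

The first two identities in \eqref{bv} follow from \eqref{jump}, which also gives $u_1=-aP+R_0$ on $\Sigma$. The first two equations of \eqref{sym} are
\begin{align*}
P_t+MP_x+\partial_xu_1+\dv_yv&=R_1,\\
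\partial_tu_1+M\partial_xu_1+P_x&=R_1 .
\end{align*}
Subtracting $M$ times the first from the second, we obtain
\begin{equation}\label{elim}
Tu_1+XP-M\dv_yv=R_1 .
\end{equation}
This proves the third identity in \eqref{bv}. We apply $2MT$ to that identity and use the first one, which gives $\cB_2P=R_2$. Finally, we substitute $Y^2P=T^2P-X^2P+R_2$.
\end{proof}

\begin{rem}\label{linear}
Without the remainders, \eqref{box}, \eqref{bP} and the exit condition form a closed problem for $P$. For a solution of $\Box r=0$, the energy
\[
E_0[r]=\int_\Omega\big(|Tr|^2+|Xr|^2+|Yr|^2+2M\,Tr\,Xr\big)
\]
is positive because $M<1$, and $E_0[r]'=2\beta^2\big[\int Tr\,Xr\,dy\big]_{x=0}^{x=\ell}$. Therefore
\[
\big(\mu E_0[TP]+E_0[XP]\big)'=-4M\beta^2\int_\Sigma|TXP|^2 .
\]
This identity holds for shocks of every strength.
\end{rem}

\section{Fourier analysis of the linear system}\label{Fourier}

The next lemma is a quantitative form of the absence of undamped modes. It holds for any value $a>0$ in the definition of $\cB_1$.

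\begin{lem}\label{res}
Let $q$ be smooth on $\R\times\overline\Omega$, compactly supported in $t$, and zero at $x=\ell$. Then
\[
\|q\|_{L^2(\R\times\Omega)}+\|Xq\|_{L^2(\R\times\Omega)}\le C\|\Box q\|_{H^2(\R\times\Omega)}+C\|\cB_1q\|_{H^1(\R\times\Sigma)} .
\]
If $q$ has zero mean in $y$, the same estimate holds with $\cB_2$ in place of $\cB_1$.
\end{lem}

\begin{proof}
We take the Fourier transform in $(t,y)$, with dual variables $(\tau,k)$, and write
\[
\hat q=e^{iM\tau x/\beta^2}w(\eta),\qquad \eta=\frac{\ell-x}{\beta^2}\in(0,\Lambda),\qquad\Lambda=\frac{\ell}{\beta^2}.
\]
Then $X$ acts on $w$ as $-\partial_\eta$, and $w(0)=0$. Put $\kappa=\beta|k|$, $\omega^2=\tau^2-\kappa^2$ and $\lambda=1+|\tau|+\kappa$. Up to sign, $\Box q$ becomes $f=w''+\omega^2w$, and the boundary operators become
\begin{align*}
b_1(w)&=w'(\Lambda)+ia\tau w(\Lambda),\\
b_2(w)&=2iM\tau w'(\Lambda)-\big((1+\mu)\tau^2-\kappa^2\big)w(\Lambda).
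\end{align*}
By Plancherel's theorem it suffices to prove
\begin{equation}\label{ode}
\|w\|_{H^1(0,\Lambda)}\le C\lambda^2\|f\|_{L^2}+C\lambda|b(w)|,
\end{equation}
where either $b=b_1$, or $b=b_2$ and $k\neq0$. In the second case $\kappa$ is bounded below by a positive constant. We use the decomposition
\[
w=w_0+\frac{b(w)-b(w_0)}{b(\sigma)}\,\sigma,
\]
where $w_0$ is a particular solution, $\sigma$ solves the homogeneous equation, and both vanish at $0$.

Suppose first that $\omega^2\ge0$. We take $\sigma=\sin(\omega\eta)/\omega$, which means $\eta$ if $\omega=0$, and $w_0(\eta)=\int_0^\eta\sigma(\eta-\eta')f(\eta')\,d\eta'$. Then $|\sigma|+|\sigma'|\le C$ and $|w_0|+|w_0'|\le C\|f\|_{L^2}$, so $|b(w_0)|\le C\lambda^2\|f\|_{L^2}$. Since $\sigma$ is real and $|\tau|\ge\max(|\omega|,\kappa)$,
\begin{align*}
|b_1(\sigma)|^2&\ge\cos^2(\omega\Lambda)+a^2\sin^2(\omega\Lambda)\ge c_0,\\
|b_2(\sigma)|^2&\ge\tau^2\big(4M^2\cos^2(\omega\Lambda)+\mu^2\sin^2(\omega\Lambda)\big)\ge c_0\kappa^2 .
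\end{align*}
This gives \eqref{ode}.

Suppose now that $\omega^2=-\nu^2$ with $0<\nu\le\kappa$. We take $\sigma=\sinh(\nu\eta)/\sinh(\nu\Lambda)$. Then $0\le\sigma\le1$, $0<\sigma'\le\sigma'(\Lambda)$ and $\Lambda^{-1}\le\sigma'(\Lambda)\le\Lambda^{-1}+\nu$. In particular, $\|\sigma\|_{H^1}\le C\lambda$. Let $w_0$ be the solution vanishing at both endpoints. Testing its equation with $w_0$ and with $\sigma$, we get
\[
\|w_0\|_{H^1}\le C\|f\|_{L^2},\qquad w_0'(\Lambda)=\int_0^\Lambda f\sigma\,d\eta .
\]
Hence $|b(w_0)|\le C\lambda\|f\|_{L^2}$. Moreover, $|b_1(\sigma)|\ge\Lambda^{-1}$. Distinguishing $|\tau|\ge\kappa/2$ from $|\tau|<\kappa/2$, we also find
\[
|b_2(\sigma)|\ge c_0\big(|\tau|+|(1+\mu)\tau^2-\kappa^2|\big)\ge\tfrac12c_0\min(\kappa,\kappa^2).
\]
Again \eqref{ode} follows.
\end{proof}

The following lemma is not used in the proofs of the theorems. It shows that the linearized problem has no uniform exponential rate.

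\begin{lem}\label{slow}
For large $|k|$, the linearization of \eqref{sym}, \eqref{jump} has a nonzero solution proportional to $e^{i\tau t+ik\cdot y}$ with
\[
\operatorname{Im}\tau=\frac{2\pi^2M\beta^4}{\mu\ell^3|k|^2}+O(|k|^{-3}).
\]
\end{lem}

\begin{proof}
Let $w=\sin(\omega\eta)$ and $\tau=\kappa(1+\omega^2/\kappa^2)^{1/2}$, with $\omega$ complex. The condition $b_2(w)=0$ reads
\[
(\mu\tau^2+\omega^2)\sin(\omega\Lambda)=2iM\tau\omega\cos(\omega\Lambda).
\]
After division by $\kappa^2$ it is analytic in $(\omega,1/\kappa)$, and at $1/\kappa=0$ it has the simple root $\pi/\Lambda$. The implicit function theorem gives a root
\[
\omega=\frac\pi\Lambda+\frac{2\pi iM}{\mu\Lambda^2\kappa}+O(\kappa^{-2}),
\]
and the formula for $\operatorname{Im}\tau$ follows. We have found $P$ with $\Box P=0$, $\cB_2P=0$ on $\Sigma$, and $P=0$ at $x=\ell$.

Define $\psi$ and the values of $u,S$ on $\Sigma$ by the linear part of \eqref{jump}, and extend $u,S$ by solving $D_0u=-\nabla P$, $D_0S=0$. The residual $\theta=D_0P+\dv u$ satisfies $D_0\theta=0$. The computation in Lemma \ref{wave} gives $-2M^2T\theta=\cB_2P=0$ on $\Sigma$. Since $\tau\ne0$, we conclude that $\theta=0$.
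\end{proof}

\section{Estimates for the nonlinear system}\label{estimates}

Throughout this section we assume \eqref{H}. The letter $q$ ranges over the functions $\tp^\alpha P$ with $|\alpha|\le N-2$, and $\sum_q$ denotes the sum over them. We first determine which derivatives have to be estimated.

\begin{lem}\label{norms}
We have
\begin{gather}
\|W\|_N\le C\sum_{|\alpha|\le N}\|\tp^\alpha W\|_0,\qquad
\cH_N\le C\sum_{|\alpha|\le N}\big(\|\tp^\alpha W\|_0+|\tp^\alpha W|_0\big),\label{n1}\\
\|P\|_N\le C\sum_q\big(\|\partial Tq\|_0+\|\partial Xq\|_0\big)+C\eps\|W\|_N,\label{n2}\\
\sum_{|\alpha|\le N}\|\tp^\alpha W\|_{L^2(\Sigma)}\le C\sum_q\|\partial^2q\|_{L^2(\Sigma)}+C\|P\|_N+C\eps\cH_N .\label{n3}
\end{gather}
\end{lem}

\begin{proof}
At $Z=0$ the eigenvalues of $A_1$ are $M$ and $M\pm1$, so this matrix is invertible. By \eqref{sym}, $\partial_xW$ is a constant linear combination of tangential derivatives of $W$, plus terms $\Phi(x,Z)Z\,\partial W$. We differentiate this identity at most $N-1$ times and use induction on the number of normal derivatives. By Lemma \ref{rem}, the errors are at most $C\eps\|W\|_N$ in $\Omega$ and $C\eps\cH_N$ on $\partial\Omega$. Absorbing them gives \eqref{n1}.

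The sum in \eqref{n2} bounds every second derivative of $q$ that contains $\partial_t$ or $\partial_x$. Equation \eqref{box} then bounds $\Delta_yq$, hence $\nabla_y^2q$, and inductively the derivatives of $P$ with more normal derivatives. Here \eqref{box} is differentiated at most $N-2$ times, so the errors are at most $C\eps\|W\|_N$. It remains to treat the orders zero and one. The functions $TP$ and $\nabla_yP$ vanish at $x=\ell$, so Poincar\'e's inequality applies to them. By \eqref{bv}, the mean of $XP$ over $\Sigma$ equals that of $aTP+R_1$, and $|R_1|_0\le C\eps\|W\|_2$. This bounds $XP$, again by Poincar\'e's inequality. Finally, $\|P\|_0\le C\|P_x\|_0$.

On $\Sigma$, the functions $u_1$ and $S$ are constant multiples of $P$ up to $R_0$. By \eqref{bv}, the quantities $Tv$, $\dv_yv$ and $\operatorname{curl}_yv$ are linear combinations of first derivatives of $P$ up to $R_1$. By \eqref{jump}, the mean of $v$ is that of a term $R_0$. We differentiate tangentially and use the div--curl identity on $\TT$. The derivatives of $P$ of order $N$ that occur contain at most one normal derivative, so they are among the $\partial^2q$. Those of lower order are bounded by the trace theorem. This proves \eqref{n3}.
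\end{proof}

We now prove the nonlinear version of Remark \ref{linear}, together with a bound for all the traces on the shock.

\begin{lem}\label{acoustic}
There are smooth functions $\cE(t)$ and $\cK(t)$ with
\[
\cE\simeq\sum_q\big(\|\partial Tq\|_0^2+\|\partial Xq\|_0^2\big),\qquad|\cK|\le C\|P\|_N^2,
\]
such that
\begin{gather}
\cE'\le C\eps\cH_N^2,\label{E}\\
\sum_{|\alpha|\le N}\int_\Sigma|\tp^\alpha W|^2\le\cK'+C\|P\|_N^2+C\eps\cH_N^2 .\label{trace}
\end{gather}
\end{lem}

\begin{proof}
\textbf{Step 1: Two currents.}
Write $\Box+h^{ij}\partial_i\partial_j=g^{ij}\partial_i\partial_j$, so that $|h|+|\partial g|\le C\eps$. Let $r$ be a constant linear combination of derivatives of $P$ of order at most $N-1$. By \eqref{box}, $g^{ij}\partial_i\partial_jr=R_N$. For a constant vector field $K$ put
\[
J_K^i[r]=2g^{ij}\partial_jr\,Kr-K^ig^{jl}\partial_jr\,\partial_lr .
\]
Then $\partial_iJ_K^i=2Kr\,g^{ij}\partial_i\partial_jr+O(\eps|\partial r|^2)$. Lemma \ref{rem} gives
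\begin{equation}\label{div}
\int_\Omega|\partial_iJ_K^i|\le C\eps\cH_N^2 .
\end{equation}
Up to errors $O(\eps|\partial r|^2)$, the components that we need are
\begin{align*}
J_T^0&=|Tr|^2+|Xr|^2+|Yr|^2+2M\,Tr\,Xr,\\
J_T^1&=-2\beta^2\,Tr\,Xr,\\
J_X^1&=-\beta^2\big(|Tr|^2+|Xr|^2-|Yr|^2\big).
\end{align*}

\textbf{Step 2: The energy.}
We define
\[
\cE=\sum_q\int_\Omega\big(\mu J_T^0[Tq]+J_T^0[Xq]\big).
\]
It has the stated size, because $M<1$ and $\mu>0$. By \eqref{div},
\[
\cE'=2\beta^2\sum_q\Big[\int_{\TT}TXq\,(\mu T^2q+X^2q)\,dy\Big]_{x=0}^{x=\ell}+O(\eps\cH_N^2).
\]
At $x=\ell$ we have $T^2q=Y^2q=0$, and therefore $X^2q=R_N$ by \eqref{box}. On $\Sigma$, \eqref{bP} gives
\begin{equation}\label{bq}
\mu T^2q+X^2q=2M\,TXq+R_N .
\end{equation}
Hence $\cE'=-4M\beta^2\sum_q\int_\Sigma|TXq|^2+O(\eps\cH_N^2)$, which implies \eqref{E}.

\textbf{Step 3: The traces.}
Call a function on $\Sigma$, depending on time, \emph{controlled} if its integral over $\Sigma$ has the form
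\[
\cK'+O\big(\|P\|_N^2+\eps\cH_N^2\big)\qquad\text{with }|\cK|\le C\|P\|_N^2 .
\]
Linear combinations of controlled functions are controlled. Multiplying $\partial_iJ_K^i$ by $1-x/\ell$ and integrating over $\Omega$, we see from \eqref{div} that
\begin{equation}\label{contr}
Tr\,Xr\qquad\text{and}\qquad|Tr|^2+|Xr|^2-|Yr|^2
\end{equation}
are controlled.

Put $q_1=T^2q$, $q_2=TXq$ and $q_3=X^2q$. We use the first expression in \eqref{contr} with $r=Tq$, $r=Xq$ and $r=Tq+Xq$. This shows that $q_1q_2$, $q_2q_3$ and $q_2^2+q_1q_3$ are controlled. Multiplying \eqref{bq} by $q_2$, we find that $q_2^2$ is controlled, and then so is $q_1q_3$. Squaring \eqref{bq} now shows that $\mu^2q_1^2+q_3^2$ is controlled. Thus $q_1^2+q_2^2+q_3^2$ is bounded above by a controlled function.

The second expression in \eqref{contr}, with $r=Tq$ and $r=Xq$, gives the same conclusion for $|YTq|^2+|YXq|^2$. Lastly, $Y^2q=q_1-q_3+R_N$, and $\Delta_yq$ bounds $\nabla_y^2q$ in $L^2(\TT)$. So $\int_\Sigma|\partial^2q|^2$ is bounded by the integral of a controlled function, and \eqref{trace} follows from \eqref{n3}.
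\end{proof}

The velocity and the entropy are estimated next. Here we use that the gas flows out of the duct.

\begin{prop}\label{Lyap}
There is a smooth function $\cG(t)\simeq\|W(t)\|_N^2$ such that
\begin{equation}\label{G}
\cG'+c_0\cH_N^2\le C\cE .
\end{equation}
\end{prop}

\begin{proof}
For $|\alpha|\le N$, the function $V=\tp^\alpha W$ satisfies $\sum_iA_i\partial_iV=R_N$. We multiply by $2e^{-x}V$ and integrate, which gives
\[
\frac{d}{dt}\int_\Omega e^{-x}A_0V\cdot V+\int_\Omega e^{-x}A_1V\cdot V+e^{-\ell}\int_{x=\ell}A_1V\cdot V
\le C\int_\Sigma|V|^2+C\eps\cH_N^2 .
\]
By \eqref{A1}, $A_1V\cdot V\ge\frac M2|V|^2-C|\tp^\alpha P|^2$, and $\tp^\alpha P=0$ at $x=\ell$. Let $\cF$ be the sum over $\alpha$ of the integrals $\int_\Omega e^{-x}A_0V\cdot V$. By \eqref{n1} we have $\cF\simeq\|W\|_N^2$ and, after absorbing $C\eps\cH_N^2$,
\begin{equation}\label{F}
\cF'+c_0\cH_N^2\le C\|P\|_N^2+C_1\sum_{|\alpha|\le N}\int_\Sigma|\tp^\alpha W|^2 .
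\end{equation}
We set $\cG=\cF-C_1\cK+C_2\cE$. By \eqref{n2},
\[
|\cK|+\|P\|_N^2\le C\cE+C\eps^2\|W\|_N^2 .
\]
Hence $\cG\simeq\|W\|_N^2$ if $C_2$ is large and $\eps_N$ is small. Combining \eqref{F} with \eqref{E} and \eqref{trace}, and absorbing $C\eps\cH_N^2$ once more, we obtain \eqref{G}.
\end{proof}

\section{Decay argument}\label{decay}

We now match the linear estimate with the nonlinear ones.

\begin{prop}\label{dec}
Assume \eqref{H} on a time interval $I$, where $\eps$ is smooth and nonincreasing and $\int_I\eps\,dt\le1$. Let $j\ge2$ and $n\ge0$ be integers with $j+5n\le N$. Then, for $s\le t$ in $I$,
\begin{equation}\label{rate}
\|W(t)\|_j\le C(1+t-s)^{-n/2}\|W(s)\|_{j+5n}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: Boundedness.}
Let $2\le j\le N$. We apply Section \ref{estimates} with $j$ in place of $N$. Since $\eps'\le0$, inequalities \eqref{E} and \eqref{G} give, for a large constant $C_3$,
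\[
(\cE+C_3\eps\cG)'\le C\eps\cE .
\]
By Gronwall's lemma, $\cE(t)\le C\|W(s)\|_j^2$. Moreover, \eqref{G} implies $\cG'+c_0\cG\le C\cE$, with a new $c_0$. Therefore
\begin{equation}\label{bdd}
\|W(t)\|_j\le C\|W(s)\|_j .
\end{equation}
Integrating \eqref{G} and using $\cE\le C\|P\|_j^2$, we also get
\begin{equation}\label{transfer}
\int_s^t\|W\|_j^2\le C\|W(s)\|_j^2+C\int_s^t\|P\|_j^2 .
\end{equation}

\textbf{Step 2: Integrated decay of the pressure.}
Let $j+5\le N$. We claim that
\begin{equation}\label{intP}
\int_s^t\|P\|_j^2\le C\|W(s)\|_{j+5}^2 .
\end{equation}
By \eqref{bdd} we may assume $t-s>2$, and we only have to integrate over $[s+1,t-1]$. Choose a cutoff $\chi$ in time, supported in $(s,t)$ and equal to $1$ on this interval, with derivatives bounded independently of $s,t$.

For $|\alpha|\le j$ put $f=\chi\tp^\alpha P$. By Lemma \ref{wave},
\[
\Box f=\chi R_{j+2},\qquad \cB_2f|_\Sigma=\chi R_{j+2},\qquad\int_\Sigma\cB_1f=\int_\Sigma\chi R_{j+1},
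\]
up to terms in which $\chi$ is differentiated. These terms contain at most $j+1$ derivatives of $P$ and are supported in two intervals of length one. We apply Lemma \ref{res} with $\cB_1$ to the mean of $f$ in $y$, and with $\cB_2$ to the rest of $f$. By Lemma \ref{rem} and \eqref{bdd},
\[
\int_s^t\big(\|f\|_0^2+\|Xf\|_0^2\big)\le C\Big(1+\int_s^t\eps^2\Big)\sup_{[s,t]}\cH_{j+4}^2\le C\|W(s)\|_{j+5}^2 .
\]
Equation \eqref{box} removes the higher normal derivatives, so
\[
\|P\|_j\le C\sum_{|\alpha|\le j}\big(\|\tp^\alpha P\|_0+\|X\tp^\alpha P\|_0\big)+C\eps\cH_j .
\]
This proves \eqref{intP}.

\textbf{Step 3: Pointwise decay.}
By \eqref{bdd}, the norm $\|W(t)\|_j$ is bounded by a constant times its value at any earlier time. Hence \eqref{transfer} and \eqref{intP} yield
\[
(1+t-s)\|W(t)\|_j^2\le C\|W(s)\|_{j+5}^2 .
\]
We divide $[s,t]$ into $n$ equal parts and apply this inequality on each of them, with the appropriate index. This gives \eqref{rate}.
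\end{proof}

\section{Conclusions}\label{conclusions}

\begin{proof}[Proof of Theorem \ref{main}]
We start from the solution given by Proposition \ref{local}.

\textbf{Step 1: The perturbation ahead of the shock.}
By compatibility, $\cU_0-\cU_-$ vanishes to infinite order at $x=-L$. We extend it from $\Omega_-(0)$ to a smooth compactly supported function on $\R\times\TT$, which is zero for $x\le-L$ and has $H^{68}$ norm at most $C\delta$. Let $t_0=2L/(U_--c_-)$. For small $\delta$, the Cauchy problem with these extended data has a smooth solution on $[0,t_0]$, within $C\delta$ of $\cU_-$ in the space-time norm $C^{66}$. By finite speed of propagation it equals $\cU_-$ for $x\le-L+(U_--c_-)t$. It agrees with $\cU$ ahead of the shock, because no characteristic enters that region from the front. Thus $\cU=\cU_-$ in $\Omega_-(t)$ for $t\ge t_0$.

On $[0,t_0]$ we take $\phi_*=0$ and $N=66$, and assume \eqref{H} with a small constant $\eps$. Let $\delta\ll\eps$. The only change in the problem behind the shock is an additional term $G$ in \eqref{jump}, which vanishes when the state ahead is $\cU_-$. Its tangential derivatives of order at most $j\le66$ are bounded in $L^2(\Sigma)$ by $C\delta(1+|d\psi|_j)$. Now $d\psi=\Gamma(W|_\Sigma-G)$, so $|d\psi|_j\le C(|W|_j+\delta)$.

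It follows that the derivatives of $G$ and all the remainders satisfy the bounds of Lemma \ref{rem}, with $C\delta$ added on the right. Since $\delta\cH_N\le\eps\cH_N^2+\delta^2/\eps$, the proofs in Section \ref{estimates} give
\[
c_0\|W\|_{66}^2-C\delta^2\le\cG\le C\|W\|_{66}^2,\qquad\cG'\le C\|W\|_{66}^2+C\delta^2 .
\]
Computing the time derivatives at $t=0$ from the equations, we have $\|W(0)\|_{66}\le C\delta$. Gronwall's lemma then gives $\|W\|_{66}+\|\phi\|_{L^\infty}\le C\delta$, which improves \eqref{H} for small $\delta$. By continuity and Proposition \ref{local}, the solution exists beyond $t_0$ and satisfies this bound on $[0,t_0]$. From now on we take $t_0$ as the initial time.

\textbf{Step 2: Global existence.}
Let $\delta_1$ be a small constant. Suppose that
\begin{equation}\label{boot}
\|W(t)\|_{36}\le\delta_1(1+t)^{-3}\qquad\text{for }0\le t\le t_1,
\end{equation}
where the norm is computed with $\phi_*=0$. By Sobolev's inequality and \eqref{Gamma}, the derivatives of $W$ and $d\phi$ up to order $34$ are bounded by $C\delta_1(1+t)^{-3}$. In particular, $|\phi|\le C(\delta+\delta_1)$.

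We now choose $\phi_*$ to be the mean of $\phi(t_1,\cdot)$. Then
\[
\|\psi(t)\|_{L^\infty}\le C\|\nabla_y\phi(t)\|_{L^\infty}+\int_t^{t_1}\|\phi_t\|_{L^\infty}\le C\delta_1(1+t)^{-2}.
\]
Hence, if $\delta_1$ is small, the assumptions of Proposition \ref{dec} hold on $[0,t_1]$ with $N=66$ and $\eps=C\delta_1(1+t)^{-2}$. Taking $j=36$ and $n=6$, we obtain
\begin{equation}\label{closed}
\|W(t)\|_{36}\le C\delta(1+t)^{-3},
\end{equation}
with $C$ independent of $t_1$. For $\delta\ll\delta_1$ this improves \eqref{boot}. By continuity and Proposition \ref{local}, the solution is global and \eqref{closed} holds for all $t$.

By \eqref{Gamma}, $\phi_t$ is integrable in time and $\nabla_y\phi$ tends to zero. Thus $\phi$ converges to a constant $\phi_\infty$, and the first estimate of the theorem follows.

\textbf{Step 3: Higher derivatives.}
We take $\phi_*=\phi_\infty$. Suppose that $\|W(t)\|_{N-30}=O(t^{-3})$ for some $N\ge66$; for $N=66$ this is \eqref{closed}. We have $\lfloor(N+1)/2\rfloor+3\le N-30$. Therefore the assumptions of Proposition \ref{dec} hold with $N+1$ in place of $N$ on an interval $[s,\infty)$, with $s$ large and $\eps$ a multiple of $(1+t)^{-2}$. The norm $\|W(s)\|_{N+1}$ is finite, because the solution is smooth. Hence $\|W(t)\|_{N+1-30}=O(t^{-3})$.

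By induction, Proposition \ref{dec} applies for every $N$, on a half-line depending on $N$. So each norm $\|W(t)\|_j$ decays faster than any power of $t$. By \eqref{Gamma}, the same is true of $\phi-\phi_\infty$ and its derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
We use the same notation, with $\psi=0$ and $\ell=L$. The conditions at the inlet are
\[
v=0,\qquad S=0,\qquad P=-Mu_1+R_0 .
\]
For the linearized conditions, the form \eqref{A1} equals $-M\beta^2u_1^2$ at $x=0$ and $M|W|^2$ at $x=L$. Thus both ends are strictly dissipative. Let $\cF_0$ be the functional $\cF$ without the weight $e^{-x}$. The standard energy identity and \eqref{n1} give, under \eqref{H},
\[
\cF_0'+c_0|W|_N^2\le C\eps\cF_0 .
\]
If $\int\eps\le1$, this implies \eqref{bdd} and $\int_s^t|W|_j^2\le C\|W(s)\|_j^2$. Inequality \eqref{F} did not use the conditions on $\Sigma$, so \eqref{transfer} follows as well.

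Moreover, \eqref{elim} gives $\cB_1P=R_1$ on $\Sigma$, now with $a=1/M$. We may therefore apply Lemma \ref{res} with $\cB_1$ to all transversal frequencies, which proves \eqref{intP} and then \eqref{rate}. Steps 2 and 3 of the preceding proof, without the front, complete the argument.
\end{proof}

We end with a comment on the rate. By Lemma \ref{slow}, a linear wave of transversal frequency $k$ can survive for a time of order $|k|^2$. Smooth data put very little energy into such waves. This is why the gradient of the solution is integrable in time, and no new shock forms, although the damping is not uniform in the frequency.

\end{document}
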